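\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}

\title{Convex integration and non-uniqueness of entropy solutions beyond the almost global lifespan for elastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Small classical solutions of the 3-D nonlinear elastic wave equation exist almost globally, and then in general develop singularities. We show that the energy inequality does not determine their further evolution. We consider isotropic hyperelastic materials whose third order constants lie in an explicit open dense set. For these we construct smooth, compactly supported, radial data, arbitrarily small in any prescribed Sobolev norm, whose classical solution has infinitely many continuations as a Lipschitz entropy solution with uniformly small strain. For small smooth plane waves we obtain infinitely many global entropy solutions. For small rough data, non-uniqueness occurs even under the null condition, among global solutions which conserve energy and do not disperse. The proofs rest on a convex integration scheme built from pressure and shear waves.\\
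\emph{keywords}: Elastic waves; entropy solutions; non-uniqueness; convex integration; almost global existence
\end{abstract}

\section{Introduction and main results}

The long time theory of nonlinear elastic waves goes back to John, who proved that small classical solutions exist almost globally \cite{John88} and that radial ones may blow up \cite{John84}. A simpler proof of the first result is due to Klainerman and Sideris \cite{KS}, and Agemi \cite{Agemi} and Sideris \cite{Sideris} obtained global existence under the null condition. Hidano and Zha \cite{HZ} used Keel-Smith-Sogge (KSS) type estimates to lower the regularity of the data, down to $H^3\times H^2$ in the radial case. All these results end where the classical solution ends. When a shock forms the strain is still small, so the model remains meaningful, and it is natural to continue the solution as a weak solution satisfying the energy inequality. Whether this gives a well-posed theory is part of the basic problem of existence and uniqueness in elastodynamics (see \cite{Ball,Daf}).

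In this paper we show that such a continuation is not unique, even for smooth data in the small data class of \cite{HZ}. The mechanism is that part of the energy lost at a shock can remain behind it, in the form of pressure and shear waves of all length scales.

Let us review the related work. An entropy solution with small strain agrees with the classical solution as long as the latter exists \cite{Daf}. Non-uniqueness through cavitation, where the strain is unbounded, was found by Pericak-Spector and Spector \cite{PSS}. Mao and Qu \cite{MQ1,MQ2} constructed non-unique $C^1$ solutions of certain nonlinear elastic wave equations by convex integration, without imposing the energy inequality. For the compressible Euler equations, non-uniqueness of entropy solutions was proved by De Lellis and Sz\'ekelyhidi \cite{DS}. It was extended to Lipschitz data by Chiodaroli, De Lellis and Kreml \cite{CDK}, to Riemann problems containing a shock by Klingenberg and Markfelder \cite{KM}, and to smooth data in \cite{CKMS}. Those constructions use the incompressible oscillations of a fluid. An elastic solid has no such modes, since each small oscillation travels with one of the wave speeds and exerts a radiation stress. To our knowledge, non-uniqueness of entropy solutions with small strain has not been shown before for 3-D hyperelastic materials. We take from \cite{DS,CDK} the notion of subsolution and the idea of feeding it by a shock, and from M\"uller and \v Sver\'ak \cite{MS} the iteration of localized laminates.

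The rest of this section states the three main results. The convex integration theorem (Theorem \ref{thm1}) is proved in Section \ref{sec2}. It is applied to small radial solutions (Theorem \ref{thm2}) in Section \ref{sec3}, and to global solutions (Theorem \ref{thm3}) in Section \ref{sec4}.

\subsection{Convex integration for nonlinear elastic wave equations}

Consider the Cauchy problem for the displacement $u(t,x)\in\R^3$, $x\in\R^3$:
\begin{equation}\label{eq}
\partial_t^2u=\nabla\cdot W'(I+\nabla u),\qquad t=0:\ u=u_0,\ u_t=u_1 .
\end{equation}
The stored energy $W(F)$ is smooth near $F=I$, frame indifferent and isotropic, with $W(I)=0$ and $W'(I)=0$. It is a symmetric function of the principal stretches, and $W_{ij}$, $W_{ijk}$ denote its derivatives with respect to them at $(1,1,1)$. We assume
\[
W_{11}=c_1^2,\qquad W_{12}=c_1^2-2c_2^2,\qquad 0<c_2<c_1 .
\]
The linear part of \eqref{eq} is then $\partial_t^2u-c_2^2\Delta u-(c_1^2-c_2^2)\nabla\nabla\cdot u$, and the null condition reads $W_{111}=0$. Write $v=u_t$, $F=I+\nabla u$ and $\partial=(\partial_t,\nabla)$. An \emph{entropy solution} is a function $u$ with bounded $\partial u$ which satisfies \eqref{eq} and
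\begin{equation}\label{ent}
\partial_t\big(\tfrac12|v|^2+W(F)\big)-\nabla\cdot\big(W'(F)^Tv\big)\le0
\end{equation}
in the sense of distributions, the initial terms included.

Our assumption on the material is
\begin{equation}\label{H}
d:=W_{111}-W_{112}\ne0,\qquad \gamma_1\ne\gamma_2,
\end{equation}
where
\[
\gamma_1=\frac{W_{111}+2W_{112}}{2c_1^2},\qquad
\gamma_2=\frac{3c_1^2-4c_2^2+W_{111}-W_{123}}{4c_2^2}.
\]

\begin{rem}
Condition \eqref{H} excludes two hyperplanes in the space of third order constants. Its second part says that the ratio of the two wave speeds changes, to first order, under a uniform dilation. It holds, together with $W_{111}\ne0$, for every Saint Venant-Kirchhoff material with positive bulk modulus; there $W_{111}=3c_1^2$, $W_{112}=W_{12}$ and $W_{123}=0$. For the Hadamard materials $W=\frac12c_2^2|F|^2+H(\det F)$ it holds when $3H'''(1)+4H''(1)\ne0$, in particular under the null condition $H'''(1)=0$.
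\end{rem}

We will use Eulerian variables. If $\nabla u$ is small, then $x\mapsto X=x+u(t,x)$ is bi-Lipschitz. Let $Z(t,\cdot)$ be its inverse, and set $P=\partial Z=(Z_t,\nabla Z)$ and $P_*=(0,I)$. Then
\[
F=(\nabla Z)^{-1},\qquad v=-FZ_t,\qquad \rho=\det\nabla Z .
\]
Up to sign, the components of $m(P)=\rho v$ are $3\times3$ minors of $P$. The Cauchy stress $\mathsf T=\rho W'(F)F^T$ is symmetric. Put
\[
\mathcal F(P)=\Big(\rho v\otimes v-\mathsf T,\ \ \rho\big(\tfrac12|v|^2+W\big),\ \ \rho\big(\tfrac12|v|^2+W\big)v-\mathsf Tv\Big),
\]
which belongs to the ten-dimensional space $\mathcal V=\mathrm{Sym}_3\times\R\times\R^3$. For bounded $f,g$, the change of variables in the weak formulation turns $\partial_tf+\nabla_x\cdot g$ into $\partial_t(\rho f)+\nabla_X\cdot(\rho fv+\rho Fg)$. Hence \eqref{eq} and \eqref{ent} are equivalent to
\begin{equation}\label{sub}
\partial_tm(\partial Z)+\nabla\cdot\Pi=0,\qquad \partial_tE+\nabla\cdot Q\le0,
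\end{equation}
with $(\Pi,E,Q)=\mathcal F(\partial Z)$.

A \emph{subsolution} is a pair $(Z,\Phi)$ satisfying \eqref{sub}, where $\partial Z-P_*$ is small in $L^\infty$ and $\Phi=(\Pi,E,Q)$ is any bounded $\mathcal V$-valued function. Its \emph{defect} is $R=\Phi-\mathcal F(\partial Z)$, and $e(R)$ denotes the scalar component of $R$. For $0<q<1$, $\eta\in\R$ and $\omega\in S^2$, let
\[
\mathbf k(\omega)=\big(k_1\,\omega\otimes\omega+k_2(I-\omega\otimes\omega),\,1,\,0\big),
\]
\[
k_1=\eta-\frac{W_{112}+qd}{2c_1^2},\qquad k_2=\eta-\frac{W_{112}+(1-q)d/2}{2c_1^2}.
\]
Our first main result is the following.

\begin{thm}\label{thm1}
Assume \eqref{H}. Let $0<q<1$, and let $\eta\ne0$ be sufficiently small and of the same sign as $\gamma_1-\gamma_2$. There is $\kappa>0$, and for each $\delta>0$ there is $\delta'>0$, with the following property. Let $(Z,\Phi)$ be a subsolution and $\Omega$ a nonempty open set. Suppose that almost every point of $\Omega$ has a neighbourhood in which $Z$ is a polynomial, $\Phi$ is continuous, and
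\begin{equation}\label{strict}
|\partial Z-P_*|+|R|<\delta',\qquad e(R)>0,\qquad \min_{\omega}\Big|\frac{R}{e(R)}-\mathbf k(\omega)\Big|<\kappa .
\end{equation}
Then there are subsolutions $(\tilde Z,\tilde\Phi)$, with infinitely many different $\tilde Z$, which equal $(Z,\Phi)$ outside $\Omega$ and satisfy
\[
\tilde\Phi=\mathcal F(\partial\tilde Z),\quad |\partial\tilde Z-P_*|\le\delta\quad\text{a.e. in }\Omega,\qquad
\partial_t\tilde E+\nabla\cdot\tilde Q=\partial_tE+\nabla\cdot Q .
\]
\end{thm}

\subsection{Non-uniqueness beyond the lifespan of small classical solutions}

As in \cite{HZ}, a vector field is called radial if it has the form $\phi(|x|)x$. Our second and principal result is the following.

\begin{thm}\label{thm2}
Assume \eqref{H} and $W_{111}\ne0$. For every $N\in\mathbb N$ and $\varepsilon>0$ there are radial $u_0,u_1\in C_0^\infty(\R^3;\R^3)$ with
\[
\|\nabla u_0\|_{H^N}+\|u_1\|_{H^N}\le\varepsilon,
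\]
and times $0<T<T'$, such that the classical solution of \eqref{eq} has lifespan $T$, and \eqref{eq} has infinitely many entropy solutions on $[0,T')$. They are compactly supported, they agree with the classical solution for $t<T$, and they satisfy $\|\partial u\|_{L^\infty}\le\varepsilon$.
\end{thm}

\begin{rem}
For $N\ge3$ the data satisfy the smallness conditions of both almost global existence theorems in \cite{HZ}, since the simultaneous rotations annihilate radial fields. We work with the full equation \eqref{eq}, of which the equation in \cite{HZ} is the quadratic truncation.
\end{rem}

\begin{rem}
The theorem concerns particular data, and it gives the continuations on a bounded time interval. The continuations are not required to be radial or piecewise smooth. We make no claim about uniqueness in those smaller classes.
\end{rem}

\subsection{Global entropy solutions}

Our third main result gives non-unique solutions which exist for all time.

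\begin{thm}\label{thm3}
Assume \eqref{H}, and let $N\in\mathbb N$ and $\varepsilon>0$.

{\rm(i)} If $W_{111}\neq0$, there are smooth data depending only on $x_1$, with $(\nabla u_0,u_1)$ compactly supported in $x_1$ and of $C^N$ norm at most $\varepsilon$, for which \eqref{eq} has infinitely many global entropy solutions. They are periodic in $x_2,x_3$ and satisfy $\|\partial u\|_{L^\infty}\le\varepsilon$.

{\rm(ii)} For any value of $W_{111}$, there are data with $\|(\nabla u_0,u_1)\|_{L^2\cap L^\infty}\le\varepsilon$ for which \eqref{eq} has infinitely many global solutions with $\|\partial u\|_{L^\infty}\le\varepsilon$ and with equality in \eqref{ent}. For each of them, the energy in $\{|x|<1\}$ is a positive constant.
\end{thm}

\begin{rem}
In {\rm(ii)} we have $\|\langle x\rangle^{-1/2}\partial u\|_{L^2([0,T]\times\R^3)}\ge cT^{1/2}$. Thus the KSS bound by $(\log(2+T))^{1/2}$ fails for small energy conserving weak solutions, even under the null condition.
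\end{rem}

\section{Proof of Theorem \ref{thm1}}\label{sec2}

We first compute the defect carried by a small plane wave. We then show that, under \eqref{H}, a fixed fraction of any defect satisfying \eqref{strict} can be turned into such a wave. Finally we localize the waves and iterate. The localization must keep $\Pi$ symmetric, that is, it must respect the balance of angular momentum. This is where the polynomial structure of $Z$ is used.

A \emph{state} is a pair $\zeta=(P,\Phi)$. Two states $\zeta_0,\zeta_1$ are \emph{compatible} if $\zeta_1-\zeta_0=(b\otimes\xi,\Psi)$, where $b\in\R^3$, $\xi=(\xi_0,n)$, $|n|=1$, and $\Psi=(\Psi_\Pi,\Psi_E,\Psi_Q)$ satisfies
\begin{equation}\label{RH}
\xi_0\big(m(P_1)-m(P_0)\big)+\Psi_\Pi n=0,\qquad \xi_0\Psi_E+\Psi_Q\cdot n=0 .
\end{equation}
Since $m$ consists of minors, $m(P+b\otimes\xi)-m(P)$ is linear in $\xi$ for fixed $P$ and $b$. For $\nu\in S^2$ set
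\[
\mathbf p(\nu)=\Big(-\frac{W_{112}I+d\,\nu\otimes\nu}{2c_1^2},\ 1,\ c_1\nu\Big).
\]

\begin{Lemma}\label{waves}
There is a compact set $\mathcal S\subset\{(\Pi,1,Q):\tr\Pi=-\gamma_2\}$ with the following property. Let $\delta$ be small, $|P-P_*|\le\delta$ and $\nu\in S^2$. Then there are $b,\xi$ with $|b|+|\xi|\le C$ such that, with $\Psi=\mathcal F'(P)[b\otimes\xi]$ and $|A|\le\delta$, the states $(P,\Phi)\pm A(b\otimes\xi,\Psi)$ are compatible and
\[
\mathcal F(P+Ab\otimes\xi)-\mathcal F(P)-A\Psi=A^2\big(c_1^2\mathbf p(\nu)+O(\delta)\big).
\]
For another choice of $b,\xi$, the same holds with $c_1^2\mathbf p(\nu)$ replaced by $c_2^2\mathbf s$ for some $\mathbf s\in\mathcal S$.
\end{Lemma}

\begin{proof}
Let $(v,F)$ correspond to $P$. The acoustic tensor $a\mapsto W''(F)[a\otimes\nu]\nu$ is symmetric. Let $a$ be a unit eigenvector, with eigenvalue $c^2$ and $c>0$. The pairs $(v,F)$ and $(v-sca,F+sa\otimes\nu)$ satisfy, up to $O(s^2)$, the Rankine-Hugoniot conditions for momentum and energy across $\nu\cdot x=ct$. Pass to Eulerian variables. The inverse of a rank one perturbation of a matrix is a rank one perturbation of its inverse, so the second pair becomes $P+(s+O(s^2))b\otimes\xi$. Here $(b,\xi)=(-a,(-c,\nu))+O(\delta)$, and we normalize $|n|=1$. Differentiating the jump conditions at $s=0$ gives the compatibility.

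Either $(c,a)=(c_1,\nu)+O(\delta)$, after a choice of sign, or $c=c_2+O(\delta)$ and $a\cdot\nu=O(\delta)$. Both cases occur. It therefore remains to find the coefficient of $s^2$ in $\mathcal F(P_*-sa\otimes(-c,\nu))$ for the exact pressure and shear waves.

For $(c,a)=(c_1,\nu)$ we have $\rho=1-s$, stretches $((1-s)^{-1},1,1)$, and $v=-c_1s\nu+O(s^2)$. Up to $O(s^3)$, the principal values of $\mathsf T$ are
\[
c_1^2(s+s^2)+\tfrac12W_{111}s^2\ \text{ along }\nu,\qquad W_{12}s+\tfrac12W_{112}s^2\ \text{ on }\nu^\perp .
\]
The coefficient is therefore $c_1^2\mathbf p(\nu)$.

For $c=c_2$ and $a\perp\nu$ we have $\rho=1$, $v=-c_2sa$, and stretches $1$ and $1\pm s/2+s^2/8+O(s^4)$. The energy density is $c_2^2s^2+O(s^3)$. Since $\tr\mathsf T=\sum_i\lambda_i\partial W/\partial\lambda_i$, where $\lambda_i$ are the stretches,
\[
\tr\mathsf T=\big(c_2^2+\tfrac14(W_{11}+2W_{12})+\tfrac14(W_{111}-W_{123})\big)s^2+O(s^3).
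\]
Thus the coefficient is $c_2^2(\Pi,1,Q)$ with $\tr\Pi=-\gamma_2$. Let $\mathcal S$ be the set of these vectors $(\Pi,1,Q)$, as $(\nu,a)$ ranges over all orthonormal pairs.
\end{proof}

In a strained state we cannot choose the polarization of a shear wave. The next lemma is formulated so that we do not need to.

\begin{Lemma}\label{surround}
For $q,\eta$ as in Theorem \ref{thm1} there is $\kappa>0$ such that, for all $\omega\in S^2$ and all unit vectors $\mathbf a\in\mathcal V$ with $e(\mathbf a)=0$,
\[
\max\Big\{\max_{\nu}\ \mathbf a\cdot(\mathbf p(\nu)-\mathbf k(\omega)),\ \min_{\mathbf s\in\mathcal S}\ \mathbf a\cdot(\mathbf s-\mathbf k(\omega))\Big\}\ge4\kappa .
\]
\end{Lemma}

\begin{proof}
Let $L(\Pi,E,Q)=\tr\Pi+\gamma_1E$, $\mathcal V_0=\ker L$ and $\mathbf i=(I,0,0)$. The vectors $\mathbf p(\nu)$ lie in $\mathcal V_0$. They span this nine-dimensional space, because $d\ne0$ and the functions $\nu_i\nu_j$ $(i\le j)$ and $\nu_i$ are linearly independent on $S^2$. Choose an even, continuous, positive probability density $\varpi(\nu\cdot\omega)$ on $S^2$ for which $(\nu\cdot\omega)^2$ has mean $q$. Then
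\[
\mathbf k(\omega)=\int_{S^2}\mathbf p(\nu)\varpi(\nu\cdot\omega)\,d\nu+\eta\mathbf i .
\]
The functional $\varphi(R)=\mathbf a\cdot(R-e(R)\mathbf k(\omega))$ is nonzero and vanishes at $\mathbf k(\omega)$. Suppose that $\varphi(\mathbf p(\nu))\le0$ for all $\nu$. By the equivalence of norms on $\mathcal V_0^*$,
\[
\|\varphi|_{\mathcal V_0}\|\le C\int_{S^2}|\varphi(\mathbf p(\nu))|\varpi\,d\nu=C\eta\varphi(\mathbf i).
\]
Since $\varphi\ne0$, it follows that $\eta\varphi(\mathbf i)>0$. Every $\mathbf s\in\mathcal S$ is the sum of $\frac13(\gamma_1-\gamma_2)\mathbf i$ and a bounded element of $\mathcal V_0$. Hence, for small $\eta$,
\[
\varphi(\mathbf s)\ge\big(\tfrac13|\gamma_1-\gamma_2|-C|\eta|\big)|\varphi(\mathbf i)|>0 .
\]
So the expression in the lemma is positive. It is continuous in $(\omega,\mathbf a)$, and compactness gives $\kappa$.
\end{proof}

For $M\ge1$ and $0<\delta<1$, define the bounded open set
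\[
\mathcal G=\Big\{\zeta:\ e(R)>0,\ \ \min_\omega\Big|\frac R{e(R)}-\mathbf k(\omega)\Big|<\kappa,\ \ |P-P_*|+M\sqrt{e(R)}<\delta\Big\},
\]
where $R=\Phi-\mathcal F(P)$. It contains the states satisfying \eqref{strict} if $\delta'$ is small.

\begin{Lemma}\label{split}
There are $M\geq1$ and $\varrho<1$ such that, for all small $\delta$, every $\zeta\in\mathcal G$ is the midpoint of two compatible states $\zeta_\pm\in\mathcal G$ with $P_+\ne P_-$ and $e(R_\pm)\le\varrho\,e(R)$.
\end{Lemma}

\begin{proof}
Write $R/e(R)-\mathbf k=\ell\mathbf a$, where $\mathbf k=\mathbf k(\omega)$, $0\le\ell<\kappa$, $|\mathbf a|=1$ and $e(\mathbf a)=0$. Take the wave of Lemma \ref{waves} selected by Lemma \ref{surround}. Set
\[
\zeta_\pm=\zeta\pm A(b\otimes\xi,\Psi),\qquad A^2=\theta e(R),
\]
with $\theta<1$ to be fixed. For small $\delta$, and for either sign,
\[
R_\pm=R-\tau e(R)\mathbf g,\qquad e(\mathbf g)=1,\qquad \tfrac12c_2^2\theta\le\tau\le2c_1^2\theta,
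\]
where $|\mathbf g-\mathbf k|\le C$ and $\mathbf a\cdot(\mathbf g-\mathbf k)\ge2\kappa$. With $\tau'=\tau/(1-\tau)$ we get
\begin{align*}
\Big|\frac{R_\pm}{e(R_\pm)}-\mathbf k\Big|^2&=\big|(1+\tau')\ell\mathbf a-\tau'(\mathbf g-\mathbf k)\big|^2\\
&\le(1+\tau')^2\ell^2-4\tau'(1+\tau')\kappa\ell+C^2\tau'^2 .
\end{align*}
The right-hand side is convex in $\ell$. It equals $C^2\tau'^2$ at $\ell=0$, and is at most $\kappa^2-2\tau'\kappa^2+C^2\tau'^2$ at $\ell=\kappa$. Both values are less than $\kappa^2$ once $\theta$ is fixed small enough, independently of $\delta$.

Finally $e(R_\pm)\le\varrho e(R)$ with $\varrho=1-c_2^2\theta/2$, and $|P_\pm-P|\le C\sqrt{e(R)}$. Any $M\ge1$ with $M(1-\sqrt\varrho)\ge C$ gives $\zeta_\pm\in\mathcal G$.
\end{proof}

Fix such $M$ and $\delta$. For an open set $\mathcal O\subset\mathcal G$, let $\mathcal O^{(1)}\supset\mathcal O$ be the union of all closed segments joining compatible states of $\mathcal O$. Put
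\[
\Theta_n(a)=a\otimes n+n\otimes a-(a\cdot n)\,n\otimes n ,
\]
a symmetric matrix with $\Theta_n(a)n=a$. The set $\mathcal O^{(1)}$ is open. Indeed, after a small translation of a segment, \eqref{RH} is restored by adding a small matrix $\Theta_n(a)$ to $\Psi_\Pi$.

Call a subsolution \emph{admissible} if almost every point of $\Omega$ has a neighbourhood in which $Z$ is a polynomial, $\Phi$ is continuous, and $(\partial Z,\Phi)\in\mathcal G^{(1)}$. A \emph{modification} in an open set is a compactly supported change of $(Z,\Phi)$ in that set which preserves admissibility and the distribution $\partial_tE+\nabla\cdot Q$.

\begin{Lemma}\label{local}
Let $(Z,\Phi)$ be admissible, and let $(\partial Z,\Phi)\in\mathcal O^{(1)}$ on a bounded open set $\Omega_1\subset\Omega$. For every $\epsilon>0$ there is a modification in $\Omega_1$ which changes $Z$ by less than $\epsilon$, and after which $(\partial Z,\Phi)\in\mathcal O$ on an open subset of $\Omega_1$ whose complement in $\Omega_1$ has measure less than $\epsilon$.
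\end{Lemma}

\begin{proof}
Write $z=(t,X)$. By Vitali's covering theorem it suffices to treat all small cubes centered at a point $z_0$ near which $Z$ is a polynomial and $\Phi$ is continuous. Let the state at $z_0$ be $(1-\vartheta)\zeta_0+\vartheta\zeta_1$, where $\zeta_0,\zeta_1\in\mathcal O$ are compatible and $\zeta_1-\zeta_0=(b\otimes\xi,\Psi)$. We may assume $0<\vartheta<1$.

Let $s$ be the $1$-periodic function equal to $1-\vartheta$ on $[0,\vartheta)$ and to $-\vartheta$ on $[\vartheta,1)$. Let $s_j$ be its $j$-th periodic primitive of mean zero. Let $0\le\chi\le1$ be a piecewise polynomial $C^{N+1}$ cutoff, compactly supported in the cube and equal to $1$ on most of it. The integer $N$ is fixed below. Put
\[
f_j=\lambda^{-j}\chi\,s_j(\lambda\xi\cdot z),\qquad \partial_n=n\cdot\nabla .
\]
For $j\le N+1$ and $|\gamma|=j$ we have $\partial^\gamma f_j=\xi^\gamma\chi s+O(\lambda^{-1})$, and the lower derivatives of $f_j$ are $O(\lambda^{-1})$.

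We replace $Z$ by $Z+b\,\partial_n^Nf_{N+1}$. This changes $m$ by
\[
\sum_{i=0}^3M_i\,\partial_n^N\partial_if_{N+1},
\]
where the $M_i(z)$ are vector valued polynomials determined by $Z$ and $b$. Take $N\ge2+\max_i\deg M_i$. By the Leibniz rule, this change equals $\partial_n^2V$, where
\[
V=\sum_{i=0}^3\sum_{j=0}^{N-2}(-1)^j(j+1)\,\partial_n^jM_i\ \partial_n^{N-2-j}\partial_if_{N+1}.
\]
The symmetric matrix $B=\partial_nV\otimes n+n\otimes\partial_nV-(\nabla\cdot V)\,n\otimes n$ has compact support. It satisfies
\[
\nabla\cdot B=\partial_n^2V,\qquad \partial_tB=\xi_0\chi s\,\Theta_n(M_\xi)+O(\lambda^{-1}),\qquad M_\xi:=\sum_i\xi_iM_i .
\]
Since $M_\xi(z_0)=m(P_1)-m(P_0)$, condition \eqref{RH} shows that the constant symmetric matrix $K=\Psi_\Pi+\xi_0\Theta_n(M_\xi(z_0))$ satisfies $Kn=0$. Hence the symmetric, divergence free field
\[
\mathcal A=K\partial_n^2f_2-(K\nabla\partial_nf_2)\otimes n-n\otimes(K\nabla\partial_nf_2)+(K:\nabla^2f_2)\,n\otimes n
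\]
equals $\chi sK+O(\lambda^{-1})$. We add $\mathcal A-\partial_tB$ to $\Pi$, which preserves the first equation in \eqref{sub}.

Next let $\mathbf j=(\Psi_E,\Psi_Q)$, so that $\mathbf j\cdot\xi=0$. We add to $(E,Q)$ the field
\[
\mathbf j\,\partial_nf_1-(0,n)\,\mathbf j\cdot\partial f_1=\chi s\,\mathbf j+O(\lambda^{-1}),
\]
whose space-time divergence vanishes.

The new $Z$ is piecewise polynomial and the new $\Phi$ is piecewise continuous. The new state differs from
\[
(1-\vartheta)\zeta_0+\vartheta\zeta_1+\chi s\,(\zeta_1-\zeta_0)
\]
by $O(\lambda^{-1})$, plus a term which tends to zero with the size of the cube, uniformly in $\chi$ and $\lambda$. The displayed point lies on the segment $[\zeta_0,\zeta_1]$, and is an endpoint where $\chi=1$. The sets $\mathcal G^{(1)}$ and $\mathcal O$ are open. The lemma follows by choosing first the cube, then $\chi$, and then $\lambda$.
\end{proof}

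Now we prove Theorem \ref{thm1}. Cutting $\Omega$ along a grid, and working in each piece separately, we may assume that it is bounded. Let $\mathcal G_j=\mathcal G\cap\{e(R)<\varrho^j\}$. Then $\mathcal G_0=\mathcal G$, and Lemma \ref{split} gives $\mathcal G_j\subset\mathcal G_{j+1}^{(1)}$. Apply Lemma \ref{local} successively with $\mathcal O=\mathcal G_0,\mathcal G_1,\dots,\mathcal G_j$. Since $\mathcal G^{(1)}$ is bounded, every admissible subsolution has modifications for which both $\|R\|_{L^1(\Omega)}$ and the uniform change of $Z$ are as small as we wish.

Start from any admissible $(Z_0,\Phi_0)$. Choose modifications $(Z_j,\Phi_j)$ and numbers $\epsilon_j\downarrow0$ inductively, so that $\psi_j=Z_j-Z_0$ satisfies, for $j\geq1$,
\[
\|R_j\|_{L^1(\Omega)}\le2^{-j},\qquad \|\partial\psi_j-\phi_{\epsilon_j}*\partial\psi_j\|_{L^1}\le2^{-j},\qquad \|\psi_{j+1}-\psi_j\|_{L^\infty}\le2^{-j}\epsilon_j ,
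\]
where $\phi_\epsilon$ is a standard mollifier. Then $\psi_j$ converges uniformly to a Lipschitz function $\psi$, and
\[
\|\partial\psi_j-\partial\psi\|_{L^1}\le2^{-j}+C\epsilon_j^{-1}\|\psi_j-\psi\|_{L^\infty}+\|\phi_{\epsilon_j}*\partial\psi-\partial\psi\|_{L^1}\to0 .
\]
So $\partial Z_j\to\partial\tilde Z$ and $\Phi_j\to\mathcal F(\partial\tilde Z)$ in $L^1(\Omega)$, where $\tilde Z=Z_0+\psi$. The limit has all the stated properties.

Moreover $\tilde Z$ can be taken uniformly as close to $Z_0$ as we wish. The construction in Lemma \ref{local}, applied to a segment from Lemma \ref{split} with $\lambda\to\infty$, gives infinitely many admissible $Z_0$. They all lie in the closure of the set of maps $\tilde Z$, so this set is infinite. The proof of Theorem \ref{thm1} is complete.

\section{Proof of Theorem \ref{thm2}}\label{sec3}

We first construct a small radial solution whose characteristics fold at time $T$. Past this time it has two exact branches, which cannot be joined by a shock without a reflected wave. We will see that a static layer behind the shock removes the mismatch, at a cost of about half the dissipated energy. This gives an explicit subsolution, and no free boundary problem has to be solved.

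Subsolutions are most easily written in Lagrangian variables. Suppose that
\[
u_{tt}=\nabla\cdot\Sigma,\qquad \mathcal E_t+\nabla\cdot\mathcal Q\le0,\qquad \Sigma F^T\text{ is symmetric}.
\]
Passing to Eulerian variables gives a subsolution with defect
\begin{equation}\label{defect}
R=\rho\Big((W'(F)-\Sigma)F^T,\ \ \mathcal E_1,\ \ \mathcal E_1v+F\big(\mathcal Q+W'(F)^Tv\big)\Big),
\end{equation}
where $\mathcal E_1=\mathcal E-\frac12|v|^2-W(F)$. In this section we fix $q$ close to $1$ and then $\eta$ small, so that
\begin{equation}\label{k1}
k_1=-\vartheta\,\frac{W_{111}}{2c_1^2},\qquad \tfrac34<\vartheta<\tfrac54 .
\end{equation}

\subsection{A small radial solution with a fold}

Let $u=U(t,r)\omega$, with $r=|x|$ and $\omega=x/r$. From now on $v=U_t$, $w=U_r$ and $b=U/r$. Let $\mathcal W(w,b)$ be the energy at the stretches $(1+w,1+b,1+b)$, and put
\[
\sigma=\mathcal W_w,\qquad \sigma^\perp=\tfrac12\mathcal W_b,\qquad c=\sqrt{\sigma_w}.
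\]
Equation \eqref{eq} becomes $(r^2v)_t=(r^2\sigma)_r-2r\sigma^\perp$, that is,
\begin{equation}\label{rad}
U_{tt}-c^2U_{rr}=\frac Gr,\qquad G=\sigma_b\,(w-b)+2(\sigma-\sigma^\perp).
\end{equation}
By isotropy $G=(w-b)g(w,b)$ with $g$ smooth, and $g(0,0)=2c_1^2$.

Following Lewy's method \cite[Chapter V]{CH}, we regard $t,r,U,v,w$ as functions of characteristic coordinates $(\alpha,\beta)$, subject to
\begin{align}
&r_\beta=ct_\beta,&&v_\beta-cw_\beta=\tfrac Gr\,t_\beta,\label{cb}\\
&r_\alpha=-ct_\alpha,&&v_\alpha+cw_\alpha=\tfrac Gr\,t_\alpha,\qquad U_\alpha=vt_\alpha+wr_\alpha .\label{ca}
\end{align}
These equations imply $\partial_\alpha(U_\beta-vt_\beta-wr_\beta)=0$. So $dU=v\,dt+w\,dr$ if this holds on $\alpha=0$, and then $U$ solves \eqref{rad} wherever $(t,r)$ are coordinates.

Differentiating \eqref{cb} in $\alpha$ and \eqref{ca} in $\beta$ gives a semilinear system of the form $\mathbf X_{\alpha\beta}=\mathbf f(\mathbf X,\mathbf X_\alpha,\mathbf X_\beta)$. It is equivalent to \eqref{cb}--\eqref{ca} for Goursat data which satisfy \eqref{cb} on $\alpha=0$ and \eqref{ca} on $\beta=0$. We use a standard property of such systems, which follows from their Volterra integral form. If a smooth solution exists on a closed rectangle, then it persists under small smooth changes of the data and of $\mathbf f$, and it depends smoothly on them in every $C^k$.

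Let $c'=W_{111}/(2c_1)$. Choose $f_0\in C_0^\infty((0,1))$ such that $c'f_0'$ attains its minimum at a single point, where the minimum is nondegenerate. Put $f=\varepsilon_1f_0$, with $\varepsilon_1>0$ small. For a small parameter $h>0$ we prescribe
\[
(t,r,U,v,w)=(\beta,1+c_1\beta,0,0,0)\ \text{ on }\alpha=0,\qquad
t=-\frac{h\alpha}{2c_1},\ \ w=hf(\alpha)\ \text{ on }\beta=0 .
\]
The remaining data on $\beta=0$ are determined by \eqref{ca}. Write
\[
t=\beta+h\hat t,\qquad r=1+c_1\beta+h\hat r,\qquad (U,v,w)=h(\hat U,\hat v,\hat w).
\]
The system for the new unknowns is smooth in $h$ up to $h=0$. At $h=0$ it reads
\[
\hat r_\beta=c_1\hat t_\beta+c'\hat w+c_b(0,0)\hat b,\qquad \hat v_\beta-c_1\hat w_\beta=\frac{2c_1^2(\hat w-\hat b)}{1+c_1\beta},
\]
\[
\hat r_\alpha=-c_1\hat t_\alpha,\qquad \hat v_\alpha=-c_1\hat w_\alpha,\qquad \hat U_\alpha=0,
\]
where $\hat b=\hat U/(1+c_1\beta)$. Its solution is
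\[
\hat U=0,\qquad \hat w=-\frac{\hat v}{c_1}=\frac{f(\alpha)}{1+c_1\beta},\qquad
\hat r=-c_1\hat t=\frac\alpha2+\frac{c'}{2c_1}f(\alpha)\log(1+c_1\beta).
\]
Define $\beta_*$ by $\log(1+c_1\beta_*)=-c_1/\min(c'f')$. For small $h$ we obtain a solution on $[0,1]\times[0,\beta_*+1]$, whose rescaled unknowns are within $O(h)$ of these functions in every $C^k$. Here and below, constants in terms $O(h^j)$ may depend on $\varepsilon_1$.

Since $t_\beta=1+O(h)$, we may use $(t,\alpha)$ as coordinates. Then $r_t=c$, and
\[
\mu:=\frac{\partial r}{\partial\alpha}\Big|_t=h\Big(1+\frac{c'}{c_1}f'(\alpha)\log(1+c_1t)+O(h)\Big)
\]
in every $C^k$. For small $h$, therefore, $\mu$ first vanishes at a time $T=\beta_*+O(h)$ and at a single point $\alpha_*\in(0,1)$, where
\begin{equation}\label{cusp}
\mu=\mu_\alpha=0,\qquad \mu_{\alpha\alpha}>0,\qquad \mu_t<0,\qquad w_\alpha\ne0 .
\end{equation}

Behind the characteristic $\alpha=0$ we extend the solution by zero. Ahead of $\alpha=1$ we continue the same Goursat problem, in the variable $a=h(\alpha-1)\in[0,2c_1(\beta_*+2)]$. On $a=0$ and on $\beta=0$, the data are within $O(h^2)$, in every $C^k$, of those of the trivial solution
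\[
t=\beta-\frac{h+a}{2c_1},\qquad r=1+c_1\beta+\frac{h+a}2,\qquad U=v=w=0 .
\]
So the solution exists on this rectangle and remains within $O(h^2)$ of the trivial one. It joins the first piece smoothly, because the Goursat data are smooth.

Take the Cauchy data of this second piece on $t=0$, and extend them to radial $C_0^\infty(\R^3)$ data of size $O(h^2)$ in $H^{N+4}$. By the local theory \cite{HKM}, they give a smooth radial solution $\tilde u$ on $[0,\beta_*+2]$ with $\partial\tilde u=O(h^2)$. By local uniqueness, $\tilde u$ equals the Goursat solution in the characteristic triangle $\{t\ge0,\ \alpha\ge1,\ \beta\le\beta_*+1\}$. We use $\tilde u$ everywhere ahead of $\alpha=1$.

The result is a classical solution on $[0,T)$ with radial $C_0^\infty$ data and $|\partial u|\le Ch$. By \eqref{cusp}, $w_r=w_\alpha/\mu$ blows up at time $T$. At $t=0$ the region $0\le\alpha\le1$ is a shell of volume $O(h)$, in which $|\nabla^j\partial u|\le(C_j\varepsilon_1+O(h))h^{1-j}$. Hence
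\begin{equation}\label{small}
\sum_{j\le N}h^{j-3/2}\|\nabla^j\partial u(0)\|_{L^2}\le C_N\varepsilon_1+O(h^{1/2}).
\end{equation}
We fix $\varepsilon_1$ and then $h$ so that the right-hand side is much smaller than $\varepsilon$. The size of $h$ will be reduced once more below.

\subsection{The subsolution after the blow-up time}

We write $[f]=f_l-f_r$ for the jump from the right to the left side of a curve.

\begin{Lemma}\label{jump}
Let $\mathcal W$ be a smooth function of $w$ alone, with $\sigma=\mathcal W'$, $\sigma'=c^2>0$ and $\phi'=c$. Let $J=[w]$ be small and $v_l,v_r$ be bounded. Suppose that
\[
[v]=-[\phi]+O(J^4),\qquad s[v]+[\sigma]=O(J^4),\qquad s(J+y)+[v]=0 .
\]
Then, with $\bar\sigma=\frac12(\sigma_l+\sigma_r)$,
\[
y=-\frac{(\sigma'')^2}{48c^4}J^3+O(J^4),\qquad
s\big[\tfrac12v^2+\mathcal W\big]+[\sigma v]=-s\Big(\frac{\sigma''}{12}J^3+\bar\sigma y\Big)+O(J^4).
\]
\end{Lemma}

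\begin{proof}
We have $s=[\sigma]/[\phi]+O(J^3)$, and so $y=([\phi]^2-J[\sigma])/[\sigma]+O(J^4)$. The first formula follows from
\[
J[\sigma]-[\phi]^2=\frac12\int_{w_r}^{w_l}\!\!\int_{w_r}^{w_l}\big(c(w)-c(w')\big)^2\,dw\,dw'=\frac{(\sigma'')^2}{48c^2}J^4+O(J^5).
\]
The left-hand side of the second formula equals
\[
\tfrac12(v_l+v_r)\big(s[v]+[\sigma]\big)+\bar\sigma[v]+s[\mathcal W]=-s\big(\bar\sigma J-[\mathcal W]+\bar\sigma y\big)+O(J^4).
\]
The trapezoidal rule gives $\bar\sigma J-[\mathcal W]=\frac1{12}\sigma''J^3+O(J^4)$.
\end{proof}

Let $r_*=r(T,\alpha_*)$, and let $\tau=t-T>0$ be small. Constants in terms $O(\tau^j)$ may depend on $h$. By \eqref{cusp}, $\mu(t,\cdot)$ is negative exactly on one interval, of length comparable to $\sqrt\tau$. This interval is mapped onto an interval $[r_-(t),r_+(t)]$. Thus we have two exact solutions, $U_l$ for $r<r_+(t)$ and $U_r$ for $r>r_-(t)$.

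For $S\in[r_-,r_+]$, let $\alpha_l<\alpha_r$ be the smallest and the largest root of $r(t,\alpha)=S$. Then $\alpha_r-\alpha_l$ and $|J|=|[w]|$ are comparable to $\sqrt\tau$, and $\mu=O(\tau)$ between the roots. Since $\int_{\alpha_l}^{\alpha_r}\mu\,d\alpha=0$,
\begin{equation}\label{canc}
\int_{\alpha_l}^{\alpha_r}\varphi\,\mu\,d\alpha=O(\tau^2)\qquad\text{for every smooth }\varphi(t,\alpha).
\end{equation}
By \eqref{cb}--\eqref{ca}, at fixed $t$ each of $U_\alpha$, $b_\alpha$ and $v_\alpha+cw_\alpha$ is a smooth multiple of $\mu$. Hence $b$ varies by $O(\tau^{3/2})$ between the roots, and \eqref{canc} gives
\[
[U]=O(\tau^2),\qquad [b]=O(\tau^2),\qquad [v]=-\int_{w_r}^{w_l}c(w,b_l)\,dw+O(\tau^2).
\]
So we may freeze $b=b_l$ in all jumps, with errors $O(\tau^2)=O(J^4)$. At the point \eqref{cusp} we have $c_ww_\alpha=\mu_t<0$. It follows that $W_{111}J>0$.

Let $\theta=W_{12}-c_1^2k_2/k_1$. We define the shock curve $r=S(t)$ by
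\begin{equation}\label{ode}
\dot S\,[v]+[\sigma]-\frac{2\theta r_*}{S^2}[U]=0,\qquad S(T)=r_* .
\end{equation}
This equation gives $\dot S=[\sigma]/[\phi]+O(\tau^{3/2})$. The main term is a mean value of $c$. It lies between $c_r$ and $c_l$, at a distance comparable to $\sqrt\tau$ from both. On the other hand $\dot r_+=c_l$ on $S=r_+$, and $\dot r_-=c_r$ on $S=r_-$. So the vector field points strictly into the region $r_-<S<r_+$. Solve the equation from an interior point at time $T+1/j$ and let $j\to\infty$. The Arzel\`a-Ascoli theorem gives a solution of \eqref{ode} on some interval $[T,T')$. It is smooth for $t>T$, where it stays inside the region, and $\dot S=c_1+O(h)$.

Define functions of $r\geq r_*$ by
\[
Y(S(t))=-[U],\qquad y=Y',\qquad k=c_1^2y/k_1 .
\]
Differentiating the first relation gives $\dot S(J+y)+[v]=0$. Thus Lemma \ref{jump} applies with $s=\dot S$. Let $o(1)$ denote a quantity which is as small as we wish when first $h$, and then $T'-T$, is small. By \eqref{k1}, on the shock
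\begin{equation}\label{k}
k=\Big(\frac1{24\vartheta}+o(1)\Big)W_{111}J^3>0,\qquad Y=o(1)\,y,
\end{equation}
and
\begin{equation}\label{prod}
\dot S\Big(\big[\tfrac12v^2+\mathcal W\big]+k\Big)+[\sigma v]=\dot S\Big(\frac1{24\vartheta}-\frac1{12}+o(1)\Big)W_{111}J^3<0 .
\end{equation}

For $T<t<T'$ we use the exact solution $U_l$ in $r<r_*$, and $U_r$ in $r>S(t)$. In the layer $r_*<r<S(t)$ we take the displacement $(U_l+Y)\omega$, and
\[
\Sigma=\Big(\sigma_l+\frac{2\theta r_*Y}{r^2}\Big)\omega\otimes\omega+\Big(\sigma_l^\perp+\frac{\theta r_*y}r\Big)(I-\omega\otimes\omega),
\]
\[
\mathcal E=\tfrac12v_l^2+\mathcal W_l+k,\qquad \mathcal Q=-\sigma_lv_l\,\omega .
\]
The displacement is continuous, hence Lipschitz. The added stress is divergence free, and $Y,k$ do not depend on $t$. So momentum and energy are conserved inside the layer, and also across $r=r_*$, where $Y=0$. Across the shock, \eqref{ode} is the momentum balance and \eqref{prod} is the energy inequality. The sphere $\{t=T,\ r=r_*\}$ has codimension two, and so does not contribute to the divergence of a bounded field. We have obtained a subsolution on $[0,T')$.

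Its defect vanishes outside the layer. In the layer, \eqref{defect} and \eqref{k} give
\[
R=\big(c_1^2y\,\omega\otimes\omega+(W_{12}-\theta)y\,(I-\omega\otimes\omega),\ k,\ 0\big)+o(1)\,k=k\big(\mathbf k(\omega)+o(1)\big).
\]
Hence, for any given $\delta'$, \eqref{strict} holds throughout the layer when $h$ and $T'-T$ are small.

\subsection{Completion of the proof}

It remains to make $Z$ piecewise polynomial. The planar case of the next lemma is needed in Section \ref{sec4}.

\begin{Lemma}\label{poly}
Let $(Z,\Phi)$ be a subsolution which is smooth and satisfies \eqref{strict} in an open set $\Omega$. Suppose that $\Omega$ and the subsolution are either radially symmetric, with $X\ne0$ in $\Omega$, or planar, meaning that $Z=(\zeta(t,X_1),X_2,X_3)$ and that $\Phi$ and $\Omega$ are invariant under translations in $X_2,X_3$. Then $Z$ and $\Pi$ can be changed in $\Omega$, keeping the symmetry, so that the hypothesis of Theorem \ref{thm1} holds.
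\end{Lemma}

\begin{proof}
In the radial case write $Z=\zeta(t,|X|^2)X$. Take a square of side $\ell$ in the $(t,|X|^2)$ plane. Let $\chi$ be a standard cutoff in it, equal to $1$ on the concentric square of side $\ell/2$. Denote by $\mathcal T$ the second order Taylor polynomial at the center. Add to $\zeta$ the function $\chi(\mathcal T\zeta-\zeta)$, whose $C^2$ norm is $O(\ell)$. The momentum changes by some $m_1(t,|X|)\omega$, where $\omega=X/|X|$ and $\partial_tm_1=O(\ell)$. We have $\nabla\cdot(p(I-\omega\otimes\omega))=-2p\,\omega/|X|$ for radial $p$. So \eqref{sub} is restored by adding $\frac12|X|\partial_tm_1\,(I-\omega\otimes\omega)$ to $\Pi$.

In the planar case $m=-\zeta_te_1$. On a square in the $(t,X_1)$ plane, let $\partial_1\Psi=\zeta$ with $\Psi$ smooth, and let $\psi=\chi(\mathcal T\Psi-\Psi)$. Add $\partial_1\psi$ to $\zeta$ and $\partial_t^2\psi$ to $\Pi_{11}$.

In both cases $Z$ becomes a polynomial on the inner square, and the state changes by $O(\ell)$. The open condition \eqref{strict} therefore persists for small $\ell$. Do this on a family of disjoint small squares covering almost all of $\Omega$, which exists by Vitali's theorem. Then repeat in the parts of these squares outside the inner squares, where the subsolution is still smooth. Each round removes a quarter of the remaining measure in the plane. The subsolutions are uniformly bounded and are eventually constant near almost every point, so their limit has the required properties.
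\end{proof}

Let $\Omega$ be the Eulerian image of the layer. Apply Lemma \ref{poly}, and then Theorem \ref{thm1} with $\delta$ much smaller than $\varepsilon$. We get infinitely many maps $\tilde Z$ with zero defect everywhere. Their inverses give distinct, compactly supported entropy solutions on $[0,T')$, which equal the classical solution for $t<T$ and satisfy $|\partial u|\le\varepsilon$.

Finally replace $u(t,x)$ by $h^{-1}u(ht,hx)$. This preserves \eqref{eq}, \eqref{ent} and $\|\partial u\|_{L^\infty}$, and it turns \eqref{small} into the required bound on the data. The proof of Theorem \ref{thm2} is complete.

\section{Proof of Theorem \ref{thm3}}\label{sec4}

Part (i) repeats the construction of Section \ref{sec3} for a simple wave, where there are no source terms and the layer can be continued for all time. Part (ii) starts from a static inclusion.

\subsection{Plane waves}

Keep the choice \eqref{k1}. Let $\mathcal W(w)$ be the energy at the stretches $(1+w,1,1)$, and define $\sigma,c,\phi$ as in Lemma \ref{jump}, with $\phi(0)=0$. Let $f(\alpha)=\exp(-1/(1-\alpha^2))$ for $|\alpha|<1$ and $f=0$ otherwise. Define $w_0$ by $c(w_0)=c_1+\varepsilon_1f$, which is possible for small $\varepsilon_1$ since $W_{111}\ne0$. The data
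\[
u_0=e_1\int_{-\infty}^{x_1}w_0,\qquad u_1=-\phi(w_0)e_1
\]
generate a simple wave, for which $w=\partial_1u^1$ and $v=\partial_tu^1$ are given by
\[
x_1=\alpha+t\big(c_1+\varepsilon_1f(\alpha)\big),\qquad w=w_0(\alpha),\qquad v=-\phi(w).
\]
The function $f'$ is negative exactly on $(0,1)$, and has a single critical point there. Thus the characteristics first meet at one point $(T,x_*)$, and for every $t>T$ the map $\alpha\mapsto x_1$ decreases on exactly one interval.

We again have a left and a right branch, overlapping on an interval. There $c_l-c_r=(\alpha_r-\alpha_l)/t>0$, so $W_{111}J>0$, and $[\sigma]/[\phi]$ lies strictly between $c_r$ and $c_l$. The argument used for \eqref{ode} now gives, for all $t\ge T$, a solution of
\[
\dot S=[\sigma]/[\phi],\qquad S(T)=x_*,
\]
and $\dot S=c_1+O(\varepsilon_1)$. Define $y(x_1)$ for $x_1>x_*$ by $\dot S(J+y)+[v]=0$, and let $k=c_1^2y/k_1$. Lemma \ref{jump} applies with uniform constants, and $J=O(\varepsilon_1)$. So the formula for $k$ in \eqref{k}, and the inequality \eqref{prod}, hold for all $t>T$, with $O(\varepsilon_1)$ in place of $o(1)$.

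We use the two exact branches outside the layer $x_*<x_1<S(t)$. In the layer we set
\[
\partial_1u^1=w_l+y,\quad \partial_tu^1=v_l,\quad \Sigma_{11}=\sigma_l,\quad \mathcal E=\tfrac12v_l^2+\mathcal W_l+k,\quad \mathcal Q=-\sigma_lv_le_1 .
\]
The definition of $y$ ensures that a Lipschitz function $u=u^1e_1$ with these derivatives exists. We take $\Sigma$ diagonal. Its entries $\Sigma_{22}=\Sigma_{33}$ do not enter the equations, and we choose them so that the corresponding entries of $R$ equal $k_2k$.

This is a global subsolution. Its defect vanishes outside the layer, and equals $k(\mathbf k(e_1)+O(\varepsilon_1))$ in it. For small $\varepsilon_1$, apply Lemma \ref{poly}. Then apply Theorem \ref{thm1} in the part of the layer where $0<X_2,X_3<1$, and repeat the result periodically. This proves (i).

\subsection{Solutions which do not disperse}

Take $q=1/3$, and choose $\eta$ so that $k_1=k_2\ne0$. Static solutions of \eqref{rad} satisfy
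\[
rb_r=w-b,\qquad rw_r=-(w-b)g/c^2 .
\]
Let $w=\Gamma(b)$ solve $dw/db=-g/c^2$ with $\Gamma(0)=0$, so that $\Gamma'(0)=-2$. For small $b_0$, solve $rb_r=\Gamma(b)-b$ with $b(1)=b_0$. This gives an exact static solution in $r\ge1$, with $|b|+|w|\le C|b_0|r^{-3}$.

In $r<1$ set $u=b_0x$ and $\Sigma=\sigma(\Gamma(b_0),b_0)I$. The displacement and the traction are continuous across $r=1$. By \eqref{defect}, the first component of the defect in the ball is $pI$, where
\[
p=(1+b_0)^{-2}\big(\sigma(b_0,b_0)-\sigma(\Gamma(b_0),b_0)\big)=3c_1^2b_0+O(b_0^2).
\]
Give $b_0$ the sign of $k_1$. Take $\mathcal Q=0$, and choose the constant $\mathcal E$ in the ball so that $e(R)=p/k_1>0$. We obtain a static subsolution for $t\in\R$, with equality in \eqref{sub}. In the Eulerian ball $B$, the map $Z$ is linear and $R=(p/k_1)\mathbf k$. Outside $B$ the defect vanishes.

For small $b_0$, apply Theorem \ref{thm1} in $(-1,0)\times B$ and fix one of the resulting maps. Then apply it in $(0,\infty)\times B$. We obtain infinitely many energy conserving solutions for $t>-1$, which agree for $t<0$.

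Let $t_0\in(-1,0)$ be a Lebesgue point of $t\mapsto\partial u(t)\in L^2(\R^3)$, at which also $\partial u(t_0)$ obeys the $L^\infty$ bound. Multiply the test functions by cutoffs which tend to the indicator function of $\{t>t_0\}$. This shows that \eqref{eq}, and \eqref{ent} with equality, hold with the common data $(u,u_t)(t_0)$. These data are small in the stated norm if $\delta$ and $b_0$ are small. We translate $t_0$ to $0$ in the statement.

Finally, $(\tilde E-E,\tilde Q-Q)$ is divergence free and vanishes outside $(-1,\infty)\times B$. Hence $\int_B\tilde E\,dX=\int_BE\,dX$ for almost every $t$. The left-hand side is the energy in $\{|x|<1\}$. The right-hand side equals $|B|(p/k_1+O(b_0^2))$, which is a positive constant. This proves (ii), and the proof of Theorem \ref{thm3} is complete.

\begin{thebibliography}{99}

\bibitem{Agemi} R.~Agemi, Global existence of nonlinear elastic waves, Invent. Math. 142 (2000) 225--250.

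\bibitem{Ball} J.~M. Ball, Some open problems in elasticity, in \emph{Geometry, Mechanics, and Dynamics}, Springer, New York, 2002, 3--59.

\bibitem{CDK} E.~Chiodaroli, C.~De Lellis, O.~Kreml, Global ill-posedness of the isentropic system of gas dynamics, Comm. Pure Appl. Math. 68 (2015) 1157--1190.

\bibitem{CKMS} E.~Chiodaroli, O.~Kreml, V.~M\'acha, S.~Schwarzacher, Non-uniqueness of admissible weak solutions to the compressible Euler equations with smooth initial data, Trans. Amer. Math. Soc. 374 (2021) 2269--2295.

\bibitem{CH} R.~Courant, D.~Hilbert, \emph{Methods of Mathematical Physics, Vol. II}, Interscience, New York, 1962.

\bibitem{Daf} C.~M. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, Berlin, 2016.

\bibitem{DS} C.~De Lellis, L.~Sz\'ekelyhidi, Jr., On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010) 225--260.

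\bibitem{HZ} K.~Hidano, D.~Zha, Space-time $L^2$ estimates, regularity and almost global existence for elastic waves, arXiv preprint (2017).

\bibitem{HKM} T.~J.~R. Hughes, T.~Kato, J.~E. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, Arch. Rational Mech. Anal. 63 (1976) 273--294.

\bibitem{John84} F.~John, Formation of singularities in elastic waves, in \emph{Lecture Notes in Phys.}, vol. 195, Springer, Berlin, 1984, 194--210.

\bibitem{John88} F.~John, Almost global existence of elastic waves of finite amplitude arising from small initial disturbances, Comm. Pure Appl. Math. 41 (1988) 615--666.

\bibitem{KS} S.~Klainerman, T.~C. Sideris, On almost global existence for nonrelativistic wave equations in 3D, Comm. Pure Appl. Math. 49 (1996) 307--321.

\bibitem{KM} C.~Klingenberg, S.~Markfelder, The Riemann problem for the multidimensional isentropic system of gas dynamics is ill-posed if it contains a shock, Arch. Ration. Mech. Anal. 227 (2018) 967--994.

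\bibitem{MQ1} S.~Mao, P.~Qu, Non-uniqueness for the nonlinear dynamical Lam\'e system, arXiv preprint (2025).

\bibitem{MQ2} S.~Mao, P.~Qu, The null condition in elastodynamics leads to non-uniqueness, arXiv preprint (2025).

\bibitem{MS} S.~M\"uller, V.~\v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, Ann. of Math. (2) 157 (2003) 715--742.

\bibitem{PSS} K.~A. Pericak-Spector, S.~J. Spector, Nonuniqueness for a hyperbolic system: cavitation in nonlinear elastodynamics, Arch. Rational Mech. Anal. 101 (1988) 293--317.

\bibitem{Sideris} T.~C. Sideris, Nonresonance and global existence of prestressed nonlinear elastic waves, Ann. of Math. (2) 151 (2000) 849--874.

\end{thebibliography}
\end{document}
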